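\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\bn}{\mathbf n}
\newcommand{\qin}{\mathrm{in}}
\newcommand{\qout}{\mathrm{out}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\zero}{\mathsf{zero}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\start}{start}
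\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[True arithmetic in exact \cstar-algebras]{True arithmetic in the Cuntz algebra and other exact \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cuntz algebra $\cO_2$ has a computable presentation. We prove that its first-order theory is nevertheless many-one equivalent to true arithmetic. More generally, we give one effective translation of arithmetic into the language of \cstar-algebras that is correct in every infinite-dimensional, simple, unital, exact \cstar-algebra. We also show that a \cstar-algebra with a computable universal theory must be subhomogeneous. The proofs rely on property (T) and make no use of $\operatorname{MIP}^*=\operatorname{RE}$.
\end{abstract}

\maketitle

\section{Introduction}

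The \textbf{Kirchberg Embedding Problem} (KEP), which asked whether every \cstar-algebra embeds into an ultrapower of the Cuntz algebra $\cO_2$, recently received a negative answer \cite{OAI}. Fox, Goldbring, and Hart \cite{FGH} had earlier proposed to refute KEP through computability theory, as happened for the Connes Embedding Problem \cite{MIP}. Their starting point was that $\cO_2$ has a \textbf{computable presentation}: an algorithm can approximate the norm of any rational $*$-polynomial in its generators. The counterexample of \cite{OAI} is an explicit group \cstar-algebra, and it does not settle the question behind that proposal. Which questions about $\cO_2$ can an algorithm answer?

For first-order questions, an upper bound was given by Goldbring and Hart \cite{GH1}: the theory of a computably presented algebra is computable from \textbf{true arithmetic}, the set of sentences true in $(\N,+,\cdot)$. The lower bounds in the literature come from quantum complexity theory. The universal theory of the hyperfinite II$_1$ factor is not computable, and this has consequences for certain stably finite \cstar-algebras \cite{GH2}. Arulseelan and Manzoor \cite{AM} treated locally universal tracial von Neumann algebras using \cite{Lin}. These arguments need a trace, so they do not apply to $\cO_2$, and they reduce only from the halting problem.

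Our main result, Theorem \ref{main}, says that the upper bound is attained. We effectively assign to each sentence $\varphi$ of arithmetic a sentence $\theta_\varphi$ about \cstar-algebras such that
$$\theta_\varphi^A=\begin{cases}0&\text{if $\varphi$ is true,}\\ 1&\text{if $\varphi$ is false}\end{cases}$$
in \emph{every} infinite-dimensional simple exact \cstar-algebra $A$. Simplicity can be weakened to the requirement that the infinite-dimensional irreducible representations separate points. Consequently the theories of the Cuntz algebras, the CAR algebra, the Jiang--Su algebra, and $C^*_r(\mathbb F_n)$ are all many-one equivalent to true arithmetic. None of them can be axiomatized with a bounded number of quantifier alternations, and in particular none is model complete.

Our second result, Theorem \ref{universal}, needs neither exactness nor simplicity. Recall that a \cstar-algebra is \textbf{subhomogeneous} if the dimensions of its irreducible representations have a finite bound. We show that no \cstar-algebra outside this class has a computable universal theory.

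In the proofs, a natural number is stored as the central character of a finite-dimensional representation of a Kazhdan group. Induction and restriction along an endomorphism add and subtract one, and the spectral gap prevents errors from accumulating. Finitely many norm inequalities can therefore force a computation of arbitrary length. In an exact algebra the computation must stop. Finally, a formula with two quantifier blocks passes a number from one computation to the next, which lets us alternate quantifiers.

Some of these ideas are not ours. The use of property (T) against exactness goes back to Wassermann \cite{Was} and to Junge and Pisier \cite{JP}. The idea that an approximate representation of a Kazhdan group in a nuclear algebra detects only finitely many finite-dimensional representations, while an endomorphism forces it to detect larger and larger ones, is as we understand it the mechanism of \cite{OAI}. Proposition \ref{exact} and the induction step in Proposition \ref{step} are versions of that idea. Kazhdan groups shaped like ours occur in \cite{Cor,Thom}. The proof of Lemma \ref{sound} is the usual passage from almost central states to almost central vectors; related definability questions are studied in \cite{GS}. What we add is the simulation of register machines, in a form that can be realized inside cones over matrix algebras, and the translation of quantifiers.

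We finish with our conventions. \cstar-algebras are unital and nonzero, except for cones. We write $|a|^2=a^*a$, and $\HS(V,H)$ for the Hilbert--Schmidt operators from $V$ to $H$ with the unnormalized norm $\|\cdot\|_2$. A \textbf{formula} is built from norms of $*$-polynomials over $\mathbb Q(\ii)$ using rational affine functions, $\max$, $\min$, and the quantifiers $\sup$ and $\inf$ over the unit ball; see \cite{book}. We put $\Th(A)=\{(\theta,r):\theta^A<r\}$, where $\theta$ is a sentence and $r\in\mathbb Q$. The universal theory of $A$ is \textbf{computable} if an algorithm approximates $\theta^A$, to any requested precision, for sentences $\theta=\sup_{\bar x}\psi(\bar x)$ with $\psi$ quantifier-free.

We freely quantify over positive contractions and over unitaries. For the former, substitute $x^*x$. For the latter, note that a contraction $x$ lies within $2\mu(x)$ of a unitary, where $\mu(x)=\max(\|1-x^*x\|,\|1-xx^*\|)$. Every formula $\psi$ has a Lipschitz constant $L$ that can be computed from it, and the infimum of $\psi$ over the unitaries equals $\inf_x(\psi(x)+2L\mu(x))$.

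\section{Representations as counters}

Let $G\subseteq\SL_5(\Z)$ be the group of block matrices
$$\begin{pmatrix}1&x&c\\0&g&y\\0&0&1\end{pmatrix},\qquad g\in\SL_3(\Z),\quad x^{\mathsf T},y\in\Z^3,\quad c\in\Z.$$
The element $z=1+E_{15}$ is central, and $z^c$ is the commutator of $1+cE_{12}$ and $1+E_{25}$. Conjugation by $\operatorname{diag}(2,1,1,1,1)$ doubles $x$ and $c$. It defines an injective endomorphism $\alpha$ of $G$ such that $\alpha(G)$ has finite index, $\alpha(z)=z^2$, and $z\notin\alpha(G)$.

\begin{lem}
$G$ has property (T).
\end{lem}

\begin{proof}
The subgroups $G_1=\{y=0,\ c=0\}$ and $G_2=\{x=0,\ c=0\}$ are isomorphic to $\Z^3\rtimes\SL_3(\Z)$, which has property (T) \cite[Section 1.7]{BHV}. Since $G=G_2G_1\langle z\rangle$, each element of $G$ is a product of six elements of $G_1\cup G_2$. A unit vector that is sufficiently invariant under Kazhdan sets for $G_1$ and $G_2$ is moved by at most $1/12$ by all of $G_1\cup G_2$, and so by at most $1/2$ by all of $G$. The point of least norm in the closed convex hull of its orbit is a nonzero invariant vector.
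\end{proof}

Fix an integer $m\geq1$, to be specified in Fact \ref{minsky}, and set $\Gamma=G^m$. Let $z_j$ be the copy of $z$ in the $j$th factor, and let $\alpha_j$ act as $\alpha$ on that factor and as the identity on the others. As $\Gamma$ has property (T), there are a finite symmetric generating set $S$ and $\kappa\in(0,1]$ such that, for every unitary representation $\varrho$ of $\Gamma$ and every vector $\xi$,
\begin{equation}\label{gap}
\operatorname{dist}(\xi,\text{invariant vectors})\leq\kappa^{-1}\max_{s\in S}\|\varrho(s)\xi-\xi\|.
\end{equation}
We set $\eta_0=\kappa^2/64$ and $\zeta_n=\exp(2\pi\ii/2^{n+2})$ for $n\geq0$. Thus $\zeta_0=\ii$ and $\zeta_{n+1}^2=\zeta_n$.

\begin{defn}
A nonzero finite-dimensional unitary representation $\sigma$ of $\Gamma$ has \textbf{level} $\bn=(n_1,\ldots,n_m)\in\N^m$ if $\sigma(z_j)=\zeta_{n_j}1$ for all $j$.
\end{defn}

Since $z_j$ is a commutator, $\det\sigma(z_j)=1$, and hence
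\begin{equation}\label{dim}
\dim\sigma\geq2^{n_j}\qquad(1\leq j\leq m).
\end{equation}
Reduce $G$ modulo $4$ and induce the character $z\mapsto\ii$ of the central subgroup generated by $z$. The tensor product of $m$ copies of the result is a representation $\sigma^\circ$ of level $(0,\ldots,0)$ whose matrix entries lie in $\{0,\pm1,\pm\ii\}$.

There are three kinds of \textbf{instructions}. Each is legal at certain $\bn$, changes at most the coordinate $n_j$, and comes with a pair $(\beta,\gamma)$ of endomorphisms of $\Gamma$:
$$\begin{array}{c|c|c|c}
\text{instruction}&\text{legal when}&\text{new value of }n_j&(\beta,\gamma)\\ \hline
\inc_j&\text{always}&n_j+1&(\mathrm{id},\alpha_j)\\
\dec_j&n_j\geq1&n_j-1&(\alpha_j,\mathrm{id})\\
\zero_j&n_j=0&n_j&(\mathrm{id},\mathrm{id})
\end{array}$$

Suppose that $\sigma$ acts on $V$ and has level $\bn$. Induction along $\alpha_j$ gives a finite-dimensional representation $\hat\sigma$ on a space $\hat V$, and an isometry $\iota:V\to\hat V$ whose translates span $\hat V$, such that
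\begin{equation}\label{induce}
\hat\sigma(\alpha_j(g))\iota=\iota\sigma(g)\quad(g\in\Gamma),\qquad \iota^*\hat\sigma(g)\iota=0\quad(g\notin\alpha_j(\Gamma)).
\end{equation}
It follows that $\hat\sigma(z_j)^2=\zeta_{n_j}$ and that $\hat\sigma(z_l)=\zeta_{n_l}$ for $l\neq j$. Let
$$P^\pm=\tfrac12\big(1\pm\zeta_{n_j+1}^{-1}\hat\sigma(z_j)\big)$$
be the projections onto the eigenspaces of $\hat\sigma(z_j)$ for $\pm\zeta_{n_j+1}$, and let $\sigma^+$ be the restriction of $\hat\sigma$ to the range of $P^+$.

\begin{lem}\label{move}
Suppose that $\sigma$ has level $\bn$ and that an instruction with pair $(\beta,\gamma)$ is legal at $\bn$ and leads to $\bn'$. Then there are a representation $\sigma'$ of level $\bn'$ and an isometry $\tau$ with $\tau\sigma(\beta(g))=\sigma'(\gamma(g))\tau$ for all $g\in\Gamma$.
\end{lem}

\begin{proof}
For $\zero_j$ and $\dec_j$, take $\sigma'=\sigma\circ\beta$ and $\tau=1$. For $\inc_j$, take $\sigma'=\sigma^+$ and $\tau=\sqrt2P^+\iota$. This is an isometry because $\iota^*\hat\sigma(z_j)\iota=0$.
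\end{proof}

We now say what it means for a \cstar-algebra $A$ to store a number. A \textbf{pair} $(u,h)$ in $A$ consists of unitaries $u=(u_s)_{s\in S}$ and a positive contraction $h$. If $A$ is represented on $H$, if $\sigma$ is a unitary representation of $\Gamma$ on a finite-dimensional space $V$, and if $T\in\HS(V,H)$, put
$$\err(T)=\Big(\sum_{s\in S}\|u_sT-T\sigma(s)\|_2^2+\|hT-T\|_2^2\Big)^{1/2}.$$

\begin{defn}
We say that $\sigma$ is \textbf{$\eta$-present} in $(u,h)$ if $\err(T)<\eta\|T\|_2$ for some representation of $A$ and some $T$. We say that $\bn$ is $\eta$-present if some representation of level $\bn$ is.
\end{defn}

Equivalently, the spectrum of
$$\sum_{s\in S}|u_s\otimes\bar\sigma(s)-1|^2+(1-h)^2\otimes1\in A\otimes B(\bar V)$$
meets $[0,\eta^2)$. Hence the representation of $A$ can be chosen from any separating family. Also, $\sigma$ can be replaced by one of its irreducible summands, which has the same level.

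\begin{lem}\label{flat}
Let $\sigma$ be irreducible of dimension $d$, and let $u_s$ be unitaries on $H$. If $\|T\|_2=1$ and $\|u_sT-T\sigma(s)\|_2\leq\eta$ for all $s\in S$, then
$$\big\||T|-d^{-1/2}1\big\|_2\leq2\kappa^{-1}\sqrt{2\eta}.$$
\end{lem}

\begin{proof}
Put $X=u_sT$ and $Y=T\sigma(s)$. Then $|X|=|T|$ and $|Y|=\sigma(s)^*|T|\sigma(s)$. The Powers--St\o rmer inequality gives
$$\big\||X|-|Y|\big\|_2^2\leq\|X^*X-Y^*Y\|_1\leq2\eta.$$
By \eqref{gap} and Schur's lemma, $|T|$ is within $\kappa^{-1}\sqrt{2\eta}$ of its orthogonal projection $c1$ onto the scalars, and $c\geq0$. As $\|T\|_2=1$, the same bound holds for $\|c1-d^{-1/2}1\|_2$.
\end{proof}

We use exactness only through the theorem of Kirchberg that every faithful representation of an exact \cstar-algebra is a point-norm limit of u.c.p.\ maps that factor through matrix algebras \cite[Theorem 3.9.1]{BO}.

\begin{prop}\label{exact}
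Let $A$ be exact and let $(u_s)_{s\in S}$ be unitaries in $A$. Then only finitely many $\bn$ are $\eta_0$-present in $(u,h)$ for some $h$.
\end{prop}

\begin{proof}
Represent $A$ faithfully on $H$. Choose u.c.p.\ maps $A\to M_k\to B(H)$ whose composition moves each $u_s$ by at most $\eta_0^2/(2|S|)$. Dilating the images of the $u_s$ in $M_k$, we obtain unitaries $v_s\in M_{2k}$ and a u.c.p.\ map $\Psi:M_{2k}\to B(H)$ with $\|\Psi(v_s)-u_s\|\leq\eta_0^2/(2|S|)$.

Let $\sigma$ be irreducible, of dimension $d$, and $\eta_0$-present. For a tuple $w$, put $L(w)=2|S|-2\sum_s\re(w_s\otimes\bar\sigma(s))$. When the $w_s$ are unitary, this equals $\sum_s|w_s\otimes\bar\sigma(s)-1|^2$. If $L(v)\geq2\eta_0^2$, then applying $\Psi\otimes\mathrm{id}$ gives $L(u)\geq\eta_0^2$, which is false. So there is a unit vector $T\in\HS(V,\mathbb C^{2k})$ with $\|v_sT-T\sigma(s)\|_2\leq2\eta_0$ for all $s$. By Lemma \ref{flat}, $\||T|-d^{-1/2}1\|_2\leq1/2$. Since $|T|$ has rank at most $2k$, we get $(d-2k)/d\leq1/4$. Thus $d\leq 3k$, and \eqref{dim} finishes the proof.
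\end{proof}

\section{Universal theories}

A \textbf{program} is a finite directed graph whose edges are labeled by instructions. It has two distinct special vertices $\qin$ and $\qout$. At most two edges leave each vertex, and none leaves $\qout$. A \textbf{configuration} $(q,\bn)$ consists of a vertex and an element of $\N^m$. A \textbf{run} is a finite or infinite sequence of configurations, each obtained from the previous one by following an edge whose instruction is legal. The program is \textbf{acyclic} if no run visits a configuration twice.

For $a\in\N$, write $[a]=(a,0,\ldots,0)$. A program \textbf{computes} a relation $R\subseteq\N^2$ if, for each $a$, the configurations at $\qout$ that can be reached from $(\qin,[a])$ are exactly those of the form $(\qout,[b])$ with $(a,b)\in R$. Turing machines below are run on the empty input.

\begin{fact}\label{minsky}
There is an $m$ for which the following hold.
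\begin{enumerate}
\item From an index of a c.e.\ relation $R\subseteq\N^2$ one can find an acyclic program that computes $R$.
\item From a Turing machine $M$ one can find an acyclic program $P_M$ with exactly one maximal run from $(\qin,[0])$. This run ends at $\qout$ if $M$ halts with output $0$, ends elsewhere if $M$ halts with another output, and is infinite if $M$ does not halt.
\end{enumerate}
\end{fact}

This is the existence of a universal register machine \cite[Chapters 11 and 14]{Min}. Its conditional instruction is a vertex with outgoing edges $\zero_j$ and $\dec_j$, and an index is loaded by a chain of increments. For (1), guess $b$ with an incrementing loop, verify that $(a,b)\in R$, and then clean up by emptying the work registers and moving $b$ to the first one. To make the program acyclic, increment an extra register after every step that precedes the cleanup. Each loop of the cleanup strictly decreases some register.

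Fix this $m$. Also fix finite sets $F_1\subseteq F_2\subseteq\cdots$ with union $\Gamma$, such that $F_1$ contains $S$, all $\alpha_j(S)$, and all $z_j$. We write $(\beta_e,\gamma_e)$ for the pair attached to the label of an edge $e$.

\begin{defn}\label{tuple}
An \textbf{$N$-tuple} $x$ for a program consists of unitaries $u_g$ for $g\in F_N$, a positive contraction $h_q$ for each vertex $q$, and a positive contraction $k_e$ and a contraction $t_e$ for each edge $e$. Its \textbf{defect} $\df(x)$ is the maximum of the following numbers:
\begin{enumerate}
\item $\|(u_gu_{g'}-u_{gg'})h_q\|$, $\|[u_g,h_q]\|$, and $\|[u_g,k_e]\|$, whenever these are defined;
\item $\|h_q-\sum_{e\text{ leaves }q}k_e\|$, for $q\neq\qout$;
\item $\|(t_e^*t_e-1)k_e\|$, $\|(h_{q'}-1)t_ek_e\|$, and $\|(t_eu_{\beta_e(s)}-u_{\gamma_e(s)}t_e)k_e\|$, for $s\in S$ and each edge $e$, where $q'$ is the target of $e$;
\item $\|(u_{z_j}-\ii)k_e\|$, for each edge $e$ labeled $\zero_j$;
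\item $\|(1-u_{z_j})h_q\|-\frac32$, for all $j$ and $q$.
\end{enumerate}
The configuration $(q,\bn)$ is \textbf{$\eta$-present} in $x$ if $\bn$ is $\eta$-present in $((u_s)_{s\in S},h_q)$.
\end{defn}

The defect is a quantifier-free formula. The next proposition says that a tuple of small defect carries out one step of the program and reduces the error as it does so.

\begin{prop}\label{step}
For each $\eta\in(0,\eta_0]$ there is $N=N(\eta)$ with the following property. Let $x$ be an $N$-tuple, for any program and in any \cstar-algebra, with $\df(x)<1/N$. If $(q,\bn)$ is $\eta_0$-present in $x$ and $q\neq\qout$, then some configuration obtained from $(q,\bn)$ by one legal step is $\eta$-present in $x$.
\end{prop}

\begin{proof}
Suppose that there is a counterexample for every $N$. It comes with a Hilbert space $H_N$, a representation $\sigma_N$ on $V_N$ of level $\bn_N$, and a unit vector $T_N\in\HS(V_N,H_N)$ with $\err(T_N)<\eta_0$. Fix a nonprincipal ultrafilter $\cU$ on $\N$. On a set in $\cU$, the following data do not depend on $N$: the number of edges leaving $q$, their labels, and the set of $j$ for which $n_{N,j}=0$.

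For a sequence $W=(W_N)$ of finite-dimensional Hilbert spaces, let $\mathcal K(W)$ be the Hilbert space ultraproduct of the spaces $\HS(W_N,H_N)$. Bounded sequences of operators on $H_N$ act on the left. Bounded sequences of maps between the $W_N$, or between two such sequences of spaces, act on the right. The two actions commute. We drop the index $N$.

On each $\mathcal K(W)$ we now have unitaries $u_g$ for all $g\in\Gamma$. For the vertex $q$, the edges leaving it, and their targets, the quantities in (1)--(4) of Definition \ref{tuple} vanish, and those in (5) are at most $0$. In particular, for each such vertex $p$, the closure of the range of $h_p$ is invariant, and $g\mapsto u_g$ is a unitary representation on it.

Consider the representation $X\mapsto u_gX\sigma(g)^{-1}$ on the closure of $h_q\mathcal K(V)$. The vector $h_qT$ has norm at least $1-\eta_0$, and each $s\in S$ moves it by at most $\eta_0$. Since $\eta_0/\kappa<1-\eta_0$, \eqref{gap} gives a nonzero $X$ in this subspace with
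$$u_gX=X\sigma(g)\qquad(g\in\Gamma).$$
As $h_q$ is self-adjoint, $h_qX\neq0$. By (2), $k_eX\neq0$ for some edge $e$ leaving $q$. Let $q'$ be its target and put $Y=t_ek_eX$. By (1) and (3),
$$Y\neq0,\qquad h_{q'}Y=Y,\qquad u_{\gamma_e(g)}Y=Y\sigma(\beta_e(g))\quad(g\in S).$$
The last identity extends to all $g\in\Gamma$, because $Y$ lies in the range of $h_{q'}$.

We claim that $e$ is legal at $\bn_N$ for $\cU$-most $N$, and that there are representations $\sigma'_N$ of the resulting levels and a vector $Z\neq0$ with
\begin{equation}\label{goal}
h_{q'}Z=Z,\qquad u_gZ=Z\sigma'(g)\quad(g\in\Gamma).
\end{equation}
Then $\err(Z_N)/\|Z_N\|_2\to0$ along $\cU$, which contradicts the choice of the counterexamples.

\emph{The label is $\zero_j$.} The operator $u_{z_j}$ multiplies $k_eX$ by $\lim_\cU\zeta_{n_{N,j}}$, and by (4) this limit is $\ii$. The numbers $\zeta_n$ with $n\geq1$ are bounded away from $\ii$, so $n_{N,j}=0$ for $\cU$-most $N$. Take $\sigma'=\sigma$ and $Z=Y$.

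\emph{The label is $\dec_j$.} Take $\sigma'=\sigma\circ\alpha_j$ and $Z=Y$, so that \eqref{goal} holds. If $n_{N,j}=0$ for $\cU$-most $N$, then $\sigma'(z_j)=-1$ and $(1-u_{z_j})h_{q'}Z=2Z$, contrary to (5). So the instruction is legal, and $\sigma'$ has the required level.

\emph{The label is $\inc_j$.} Let $R$ be a set of representatives, containing $1$, for the left cosets of $\alpha_j(\Gamma)$. In $\mathcal K(\hat V)$, put
$$\hat Y=\sum_{r\in R}u_rY\iota^*\hat\sigma(r)^{-1}.$$
By \eqref{induce} and the identity $u_{\alpha_j(g)}Y=Y\sigma(g)$, each summand depends only on the coset of $r$. Hence $u_g\hat Y=\hat Y\hat\sigma(g)$ for all $g$. Moreover $h_{q'}\hat Y=\hat Y$ and $\hat Y\iota=Y\neq0$. Now
$$(1-u_{z_j})h_{q'}\hat YP^-=(1+\lambda)\hat YP^-,\qquad\text{where }\lambda=\lim_\cU\zeta_{n_{N,j}+1}.$$
Since $|1+\lambda|\geq2\cos(\pi/8)>\frac32$, (5) forces $\hat YP^-=0$. So we may take $\sigma'=\sigma^+$ and let $Z$ be the restriction of $\hat Y$ to the range of $P^+$.
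\end{proof}

\begin{cor}\label{run}
Let $\eta\in(0,\eta_0]$ and $N=N(\eta)$, and let $x$ be an $N$-tuple in $A$ with $\df(x)<1/N$. Suppose that $(\qin,\bn)$ is $\eta_0$-present in $x$. Then there is a run from $(\qin,\bn)$ that is infinite or ends at $\qout$, all of whose later configurations are $\eta$-present in $x$. If $A$ is exact and the program is acyclic, the run ends at $\qout$.
\end{cor}

\begin{proof}
Iterate Proposition \ref{step}. An infinite run of an acyclic program passes through infinitely many elements of $\N^m$, which Proposition \ref{exact} rules out when $A$ is exact.
\end{proof}

To get a run started, let $d^\circ=\dim\sigma^\circ$ and define $\start(u,h)$ to be the formula
$$\inf_{b_1,\ldots,b_{d^\circ}}\ \max_{s,\,l}\ \max\Big(1-\|b_1\|,\ \|(h-1)b_l\|,\ \Big\|u_sb_l-\sum_{l'}\sigma^\circ(s)_{l'l}b_{l'}\Big\|\Big).$$

\begin{lem}\label{startlem}
There is a rational $\delta_0>0$ such that $[0]$ is $\eta_0$-present in every pair with $\start(u,h)<\delta_0$.
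\end{lem}

\begin{proof}
Choose witnesses $b_l$ and, in a faithful representation, a unit vector $\xi$ with $\|b_1\xi\|>1-\delta_0$. Let $T$ send the $l$th basis vector to $b_l\xi$. Then $\|T\|_2>1-\delta_0$ and $\err(T)^2\leq d^\circ(|S|+1)\delta_0^2$. So any sufficiently small $\delta_0$ works.
\end{proof}

We next realize finite runs by tuples of defect zero. The output of such a tuple has the following property, which will be important in the next section.

\begin{defn}
A pair $(u,h)$ in $A$ is \textbf{pure of level $\bn$} if $h$ commutes with each $u_s$, and there are a representation $\sigma$ of level $\bn$ on a space $V$ and a possibly non-unital $*$-homomorphism $\rho:B(V)\to A^{**}$ such that $h\rho(1)=h$ and $hu_s=h\rho(\sigma(s))$ for all $s\in S$.
\end{defn}

\begin{lem}\label{standard}
Suppose that a program has a run from $(\qin,\bn)$ to $(\qout,\bn')$, and let $\sigma_0$ be a representation of level $\bn$ on $V_0$. Let $\pi:A\to B(H)$ be irreducible, with $\dim H$ sufficiently large in terms of the run and $\sigma_0$. Then for every $N$ there is an $N$-tuple in $A$ of defect $0$ such that:
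\begin{enumerate}
\item[(a)] some unit vector $T\in\HS(V_0,H)$ has $\err(T)=0$ with respect to $\sigma_0$ and $(u,h_\qin)$;
\item[(b)] $(u,h_\qout)$ is pure of level $\bn'$;
\item[(c)] if $\sigma_0=\sigma^\circ$, then $\start(u,h_\qin)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let the run visit the vertices $q_0,\ldots,q_L$ along the edges $e_0,\ldots,e_{L-1}$. Lemma \ref{move} gives representations $\sigma_l$ on spaces $V_l$, of the successive levels, and isometries $\tau_l:V_l\to V_{l+1}$. Put $V=\bigoplus_lV_l$ and $\sigma=\bigoplus_l\sigma_l$, and let $p_l$ be the projection onto $V_l$. Assume that $\dim H\geq\dim V$, and regard $V$ as a subspace of $H$.

By Kadison's transitivity theorem, the \cstar-algebra of those $a\in A$ for which $V$ reduces $\pi(a)$ maps onto $B(V)$. The cone $C_0((0,1],B(V))$ is projective \cite[Chapter 10]{Lor}, so evaluation at $1$ lifts to a $*$-homomorphism $\Phi$ from the cone into this algebra. Extend $\Phi$ unitally to the continuous functions $[0,1]\to B(V)$ that are scalar at $0$. Then $\pi(\Phi(f))$ acts on $V$ as $f(1)$.

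Choose continuous functions $f_{-1},f_0,\ldots,f_{L+1}:[0,1]\to[0,1]$ with $f_l(0)=0$, $f_l(1)=1$, and $f_{l+1}f_l=f_l$. Write $\sigma(g)=\exp(\ii a_g)$ with $a_g$ self-adjoint. Our tuple is the image under $\Phi$ of
\begin{align*}
u_g&=\exp(\ii f_{L+1}a_g),& h_q&=\sum_{l:\,q_l=q}f_lp_l,\\
t_e&=f_{L+1}\sum_{l:\,e_l=e}\tau_lp_l,& k_e&=\sum_{l:\,e_l=e}f_lp_l.
\end{align*}
Each $t_e$ is a contraction, since the $\tau_l$ have orthogonal domains and orthogonal ranges.

We check Definition \ref{tuple} at each point of $[0,1]$. If $f_l\neq0$ at the point for some $l\leq L$, then $f_{L+1}=1$ and $u_g=\sigma(g)$ there. Otherwise all $h_q$ and $k_e$ vanish. This gives (1), and (2) holds by construction. Item (3) follows from Lemma \ref{move} and from $(f_{l+1}-1)f_l=0$. Item (4) holds because the run is legal, and (5) because $|1-\zeta_n|\leq\sqrt2$.

For (a), normalize the inclusion $V_0\to H$. For (b), note that $h_\qout=\Phi(f_Lp_L)$, and let $\rho$ be the restriction of $\Phi^{**}$ to the constant functions with values in $B(V_L)$, viewed in the bidual of the cone. For (c), take $b_l=\Phi(f_{-1}E_{l1})$, where the $E_{ll'}$ are the matrix units of $B(V_0)$.
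\end{proof}

We can now prove the theorem toward which this section has been directed. Put $\cut(t)=\min(1,\max(0,t))$.

\begin{thm}\label{universal}
If $A$ is not subhomogeneous, then the universal theory of $A$ is not computable. If $A$ is also exact, then any oracle that approximates its universal theory computes the halting problem.
\end{thm}

\begin{proof}
Let $N=N(\eta_0)$. For a Turing machine $M$, put
$$\theta_M=\inf_x\cut\big(\max(N\df(x),\ \delta_0^{-1}\start(u,h_\qin))\big),$$
where $x$ ranges over the $N$-tuples for $P_M$. The numbers $N$ and $\delta_0$ do not depend on $M$, so $M\mapsto\theta_M$ is computable. Moving the quantifiers of $\start$ to the front turns $1-\theta_M$ into a universal sentence.

Let $K_0$ be the set of machines that halt with output $0$, and let $K_1$ be the set of those that halt with another output. If $M\in K_0$, then $\theta_M^A=0$ by Lemma \ref{standard}. Conversely, let $B$ be any \cstar-algebra with $\theta_M^B<1$. By Lemma \ref{startlem} and Corollary \ref{run}, the maximal run of $P_M$ is infinite or ends at $\qout$, and it ends at $\qout$ if $B$ is exact. Thus
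\begin{equation}\label{values}
\theta_M^B=1\quad\text{if $M\in K_1$, or if $B$ is exact and $M\notin K_0$.}
\end{equation}
The first assertion follows because $K_0$ and $K_1$ are computably inseparable. The second follows because $K_0$ is a complete c.e.\ set.
\end{proof}

A \textbf{condition} is an inequality $\theta\leq r$ with $\theta$ a sentence and $r$ rational. By the completeness theorem \cite{BYP} (see also \cite{GH2}), the finite sets of conditions that hold in no \cstar-algebra form a c.e.\ set. It follows that no effective list of additional hypotheses can repair KEP:

\begin{cor}
Let $\mathsf T$ be a c.e.\ set of conditions that holds in $\cO_2$, or in any other exact \cstar-algebra that is not subhomogeneous. Then $\mathsf T$ has a model that does not embed unitally into any ultraproduct of exact \cstar-algebras.
\end{cor}

\begin{proof}
By compactness, the set of $M$ for which $\mathsf T\cup\{\theta_M\leq\frac12\}$ has no model is c.e. It is disjoint from $K_0$, and the complement of $K_0$ is not c.e. So there are $M\notin K_0$ and a model $B$ of $\mathsf T$ with $\theta_M^B\leq\frac12$. By \eqref{values}, $\theta_M$ has value $1$ in every ultraproduct of exact algebras, and hence in every unital subalgebra of one.
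\end{proof}

\section{An interpretation of arithmetic}

To translate alternating quantifiers, we must feed the output of one tuple into another. A tuple chosen by an opposing quantifier need not be close to one from Lemma \ref{standard}, so we cannot ask for an intertwiner in operator norm. We ask instead for an intertwiner with respect to an almost invariant state. The minimax theorem makes this a first-order requirement.

Given pairs $(u,h)$ and $(u',h')$, a contraction $b$, and contractions $c=(c_s)_{s\in S}$, put
\begin{align*}
D(b)&=(1-b^*b)+(1-h)^2+|(1-h')b|^2+\sum_{s\in S}|u'_sb-bu_s|^2,\\
E(c)&=\sum_{s\in S}\re(u_s^*c_su_s-c_s).
\end{align*}
Every summand of $D(b)$ is positive, and $D(b)+E(c)$ is self-adjoint with norm at most $C=3+6|S|$. Define the formula
$$\link(u,h;u',h')=\inf_b\sup_c\big(C-\|C-D(b)-E(c)\|\big).$$

\begin{lem}\label{minimax}
With $\omega$ ranging over the states of $A$,
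$$\link(u,h;u',h')=\inf_{b}\min_\omega\Big(\omega(D(b))+\sum_{s\in S}\|\omega(u_s^*\cdot u_s)-\omega\|\Big).$$
\end{lem}

\begin{proof}
We have $C-\|C-D(b)-E(c)\|=\min_\omega\omega(D(b)+E(c))$. The function being minimized is affine and continuous in each of $c$ and $\omega$, and the state space is weak$^*$ compact. By the minimax theorem, we may exchange $\sup_c$ and $\min_\omega$. Finally, $\sup_c\omega(E(c))=\sum_s\|\omega(u_s^*\cdot u_s)-\omega\|$.
\end{proof}

Two pairs that contain the same representation, in the same irreducible representation of $A$, are linked:

\begin{lem}\label{complete}
There is a constant $K$, depending only on $|S|$ and $\kappa$, with the following property. Let $\pi:A\to B(H)$ be irreducible and infinite-dimensional, let $\sigma$ be an irreducible finite-dimensional representation of $\Gamma$ on $V$, and let $\eta\leq1$. Suppose that $T,T'\in\HS(V,H)$ are unit vectors whose errors with respect to $(u,h)$ and $(u',h')$, respectively, are at most $\eta$. Then $\link(u,h;u',h')\leq K\sqrt\eta$.
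\end{lem}

\begin{proof}
We suppress $\pi$, and all implied constants depend only on $|S|$ and $\kappa$. Let $d=\dim V$. Write $T=W|T|$ and $T'=W'|T'|$ with isometries $W,W':V\to H$. By Lemma \ref{flat}, the unit vectors $d^{-1/2}W$ and $d^{-1/2}W'$ have error $O(\sqrt\eta)$.

Put $\omega(a)=d^{-1}\Tr(W^*aW)$. Replacing $W$ by $W\sigma(s)$ does not change $\omega$, so $\|\omega(u_s^*\cdot u_s)-\omega\|=O(\sqrt\eta)$. By Kaplansky's density theorem, there is a net of contractions $b\in A$ converging strongly to $W'W^*$. Along this net, $\omega(D(b))$ converges to
$$\frac1d\Big(\|(1-h)W\|_2^2+\|(1-h')W'\|_2^2+\sum_{s\in S}\|u_s'W'-W'W^*u_sW\|_2^2\Big).$$
This is $O(\eta)$, because
$$u_s'W'-W'W^*u_sW=(u'_sW'-W'\sigma(s))-W'W^*(u_sW-W\sigma(s)).$$
Now apply Lemma \ref{minimax}.
\end{proof}

For the converse we need the first pair to be pure, but nothing is required of the second. We use the standard form \cite{Haa}. It associates to a von Neumann algebra $\mathcal M$ a Hilbert bimodule $L^2(\mathcal M)$, and to each normal state $\omega$ a unit vector $\xi\in L^2(\mathcal M)$, such that for all $a\in\mathcal M$ and all unitaries $v\in\mathcal M$,
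$$\omega(a)=\langle a\xi,\xi\rangle,\qquad\|\xi a\|=\|a^*\xi\|,\qquad\|v\xi-\xi v\|^2\leq\|\omega(v^*\cdot v)-\omega\|.$$

\begin{lem}\label{sound}
There is a rational $\delta\in(0,\delta_0]$ with the following property. In any \cstar-algebra, if $(u,h)$ is pure of level $\bn$ and $\link(u,h;u',h')<\delta$, then $\bn$ is $\eta_0$-present in $(u',h')$.
\end{lem}

\begin{proof}
Let $\sigma$, $V$, and $\rho$ witness purity. By Lemma \ref{minimax}, there are a contraction $b$ and a state $\omega$ with $\omega(D(b))<\delta$ and $\|\omega(u_s^*\cdot u_s)-\omega\|<\delta$ for all $s$. Let $\xi\in L^2(A^{**})$ be the vector associated to $\omega$. Then $\|b\xi\|^2>1-\delta$, and each of the vectors
$$\xi(1-h),\qquad(1-h')b\xi,\qquad(u_s'b-bu_s)\xi,\qquad u_s\xi-\xi u_s$$
has norm less than $\sqrt\delta$.

Put $T=b\xi h$. Then $\|T\|\geq\sqrt{1-\delta}-\sqrt\delta$ and $\|h'T-T\|\leq\sqrt\delta$. By purity, $T=T\rho(1)$ and
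$$u_s'T-T\rho(\sigma(s))=u'_sb\xi h-b\xi u_sh=(u_s'b-bu_s)\xi h+b(u_s\xi-\xi u_s)h,$$
which has norm at most $2\sqrt\delta$.

The space $L^2(A^{**})\rho(1)$ carries a left action of $A$ and a commuting unital right action of $B(V)$. As a bimodule, it is therefore $\HS(V,H')$ for some representation of $A$ on a Hilbert space $H'$. In this representation, $\err(T)^2\leq(4|S|+1)\delta$. So $\sigma$ is $\eta_0$-present in $(u',h')$ when $\delta$ is small enough.
\end{proof}

We come to the main theorem of the paper.

\begin{thm}\label{main}
There is a computable map $\varphi\mapsto\theta_\varphi$, from sentences of first-order arithmetic to sentences in the language of \cstar-algebras, with the following property. Let $A$ be an exact \cstar-algebra whose infinite-dimensional irreducible representations separate points. Then $\theta_\varphi^A=0$ if $\varphi$ is true, and $\theta_\varphi^A=1$ if $\varphi$ is false.
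\end{thm}

\begin{proof}
Take $\delta$ from Lemma \ref{sound} and $K$ from Lemma \ref{complete}. Choose $\eta\in(0,\eta_0]$ with $K\sqrt\eta\leq\delta/2$, and let $N=N(\eta)$. These constants depend on neither $\varphi$ nor $A$.

Put $\varphi$ in the form
$$\exists a_1\,\forall a_2\cdots\exists a_r\ \psi(a_1,\ldots,a_r),$$
where $r$ is odd and $\psi$ has only bounded quantifiers. Code finite sequences by natural numbers, with $0$ coding the empty sequence. For $1\leq l\leq r$, let $R_l$ be the set of $(a,b)$ such that $a$ codes a sequence of length $l-1$ and $b$ codes an extension of it by one term. When $l=r$, require in addition that the extension satisfies $\psi$. Using Fact \ref{minsky}, find an acyclic program $P_l$ that computes $R_l$.

Declare that no number \textbf{wins at stage} $r+1$, and that $a$ wins at stage $l\leq r$ if there is $b$ such that $(a,b)\in R_l$ and $b$ does not win at stage $l+1$. Then $\varphi$ is true if and only if $0$ wins at stage $1$.

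We imitate this recursion with $[0,1]$-valued formulas. Put $\Theta_{r+1}=1$. For $2\leq l\leq r$, put
\begin{multline*}
\Theta_l(u,h)=\inf_{x'}\max\Big(\cut(N\df(x')),\\
\cut\big(2\delta^{-1}\link(u,h;u',h'_\qin)-1\big),\ 1-\Theta_{l+1}(u',h'_\qout)\Big),
\end{multline*}
where $x'=(u'_g,h'_q,k'_e,t'_e)$ ranges over the $N$-tuples for $P_l$. Define the sentence $\theta_\varphi$ by the same expression with $l=1$ and with $\start(u',h'_\qin)$ in place of the link. This construction is effective.

We prove the following statements for $2\leq l\leq r+1$, by downward induction:
\begin{enumerate}
\item[(A$_l$)] If $a$ wins at stage $l$ and $[a]$ is $\eta$-present in $(u,h)$, then $\Theta_l(u,h)=0$.
\item[(B$_l$)] If $a$ does not win at stage $l$ and $(u,h)$ is pure of level $[a]$, then $\Theta_l(u,h)=1$.
\end{enumerate}
Both are trivial for $l=r+1$. Assume that they hold for $l+1$.

For (A$_l$), the hypothesis on $A$ provides an infinite-dimensional irreducible representation $\pi:A\to B(H)$, an irreducible $\sigma$ of level $[a]$ on a space $V$, and a unit vector $T\in\HS(V,H)$ with $\err(T)<\eta$. Choose $b$ with $(a,b)\in R_l$ that does not win at stage $l+1$. Apply Lemma \ref{standard} to $\pi$, to $\sigma_0=\sigma$, and to a run of $P_l$ from $(\qin,[a])$ to $(\qout,[b])$. We obtain a tuple $x'$ of defect $0$. By Lemma \ref{standard}(a) and Lemma \ref{complete},
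$$\link(u,h;u',h'_\qin)\leq K\sqrt\eta\leq\delta/2.$$
By Lemma \ref{standard}(b) and (B$_{l+1}$), $\Theta_{l+1}(u',h'_\qout)=1$. All three terms in the maximum vanish, so $\Theta_l(u,h)=0$.

For (B$_l$), let $x'$ be any tuple for which the first two terms in the maximum are less than $1$. Then $\df(x')<1/N$ and $\link(u,h;u',h'_\qin)<\delta$. By Lemma \ref{sound}, $(\qin,[a])$ is $\eta_0$-present in $x'$. As $A$ is exact and $P_l$ is acyclic, Corollary \ref{run} gives $b$ with $(a,b)\in R_l$ such that $[b]$ is $\eta$-present in $(u',h'_\qout)$. Since $a$ does not win at stage $l$, this $b$ wins at stage $l+1$. By (A$_{l+1}$), the third term equals $1$. Hence the maximum is $1$ for every $x'$, and $\Theta_l(u,h)=1$.

The same two arguments apply to $l=1$ and $a=0$. In the first, take $\sigma_0=\sigma^\circ$ and any infinite-dimensional irreducible $\pi$, and use Lemma \ref{standard}(c) in place of Lemma \ref{complete}. In the second, use Lemma \ref{startlem} in place of Lemma \ref{sound}. They show that $\theta_\varphi^A=0$ if $0$ wins at stage $1$, and that $\theta^A_\varphi=1$ otherwise.
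\end{proof}

The hypothesis on irreducible representations holds if $A$ is simple and infinite-dimensional. More generally, it holds if $A$ is primitive and infinite-dimensional, or if $A$ has no finite-dimensional representations.

A generating sequence of $A$ is an \textbf{arithmetical presentation} if the relation $\|p\|<r$, between rational $*$-polynomials in the generators and rational numbers, is definable in arithmetic. Computable presentations are arithmetical.

\begin{cor}\label{degree}
If $A$ is as in Theorem \ref{main} and has an arithmetical presentation, then $\Th(A)$ is many-one equivalent to true arithmetic.
\end{cor}

\begin{proof}
The map $\varphi\mapsto(\theta_\varphi,\frac12)$ is one reduction. The other is the argument of \cite{GH1}. Quantifiers over the unit ball may be restricted to rational polynomials in the generators of norm less than $1$. This effectively turns the assertion $\theta^A<r$ into a sentence of arithmetic.
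\end{proof}

\begin{examples}
Corollary \ref{degree} applies to the following simple exact algebras, each of which has a computable presentation:
\begin{enumerate}
\item the Cuntz algebras $\cO_n$ for $2\leq n\leq\infty$ \cite{Fox};
\item the CAR algebra and the Jiang--Su algebra \cite{G1};
\item the reduced group \cstar-algebras $C^*_r(\mathbb F_n)$ for $2\leq n<\infty$ \cite{G2}.
\end{enumerate}
\end{examples}

\begin{cor}\label{blocks}
Let $A$ be as in Corollary \ref{degree}. For every $n$, there is a \cstar-algebra that agrees with $A$ on all prenex sentences with at most $n$ blocks of quantifiers but is not elementarily equivalent to $A$. In particular, the theory of $A$ is not model complete.
\end{cor}

\begin{proof}
Let $\mathsf T_n$ be the set of conditions true in $A$ whose sentences have at most $n$ blocks. The translation in the previous proof has bounded complexity on these sentences, so $\mathsf T_n$ is arithmetical. By compactness and completeness, so is the set of $\varphi$ for which $\mathsf T_n\cup\{-\theta_\varphi\leq-\frac12\}$ has no model. By Theorem \ref{main}, this set contains only true sentences. By Tarski's theorem on the undefinability of truth, it omits some true $\varphi$.

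Thus $\mathsf T_n$ has a model $B$ with $\theta_\varphi^B\geq\frac12$, while $\theta_\varphi^A=0$. The sentences with at most $n$ blocks are closed under $\theta\mapsto-\theta$, so $B$ agrees with $A$ on all of them. The last assertion follows because a model complete theory is $\forall\exists$-axiomatizable.
\end{proof}

We close with two remarks on the scope of these results. First, exactness is what forces the computations in Theorem \ref{main} to terminate. For algebras such as $B(\ell^2)$, the Calkin algebra, and $C^*(\mathbb F_2)$, we obtain undecidability from Theorem \ref{universal} but do not determine the degree of the theory. Second, Theorem \ref{universal} cannot be strengthened by bounding the dimensions of the irreducible representations by an absolute constant, since each $M_n(\mathbb C)$ has a computable theory. We do not claim that every subhomogeneous algebra has a computable universal theory.

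\begin{thebibliography}{99}

\bibitem{AM} J. Arulseelan and A. Manzoor, \emph{The universal theory of locally universal tracial von Neumann algebras is not computable}, arXiv:2508.21709.

\bibitem{BHV} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BYP} I. Ben Yaacov and A. P. Pedersen, \emph{A proof of completeness for continuous first-order logic}, J. Symbolic Logic 75 (2010).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{\cstar-algebras and finite-dimensional approximations}, American Mathematical Society, 2008.

\bibitem{Cor} Y. de Cornulier, \emph{Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{book} I. Farah, B. Hart, M. Lupini, L. Robert, A. Tikuisis, A. Vignati, and W. Winter, \emph{Model theory of \cstar-algebras}, Mem. Amer. Math. Soc. 271 (2021).

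\bibitem{Fox} A. Fox, \emph{Computable presentations of \cstar-algebras}, J. Symbolic Logic 89 (2024).

\bibitem{FGH} A. Fox, I. Goldbring, and B. Hart, \emph{Locally universal \cstar-algebras with computable presentations}, arXiv:2303.02301.

\bibitem{G1} I. Goldbring, \emph{Computably strongly self-absorbing \cstar-algebras}, Theoret. Comput. Sci.

\bibitem{G2} I. Goldbring, \emph{Computable presentations of reduced group \cstar-algebras of hyperbolic groups}, arXiv:2610.05986.

\bibitem{GH1} I. Goldbring and B. Hart, \emph{Operator algebras with hyperarithmetic theory}, J. Logic Comput. 31 (2021).

\bibitem{GH2} I. Goldbring and B. Hart, \emph{The universal theory of the hyperfinite II$_1$ factor is not computable}, Bull. Symbolic Logic 30 (2024).

\bibitem{GS} I. Goldbring and T. Sinclair, \emph{On definability of \cstar-tensor norms}, arXiv:2509.15086.

\bibitem{Haa} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975).

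\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\operatorname{MIP}^*=\operatorname{RE}$}, arXiv:2001.04383.

\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$}, Geom. Funct. Anal. 5 (1995).

\bibitem{Lin} J. Lin, \emph{$\operatorname{MIP}^{co}=\operatorname{coRE}$}, arXiv:2510.07162.

\bibitem{Lor} T. A. Loring, \emph{Lifting solutions to perturbing problems in \cstar-algebras}, Fields Institute Monographs 8, 1997.

\bibitem{Min} M. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem{OAI} OpenAI, \emph{An explicit obstruction to nuclear norm-ultrapower embeddings}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Thom} A. Thom, \emph{Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. 4 (2010).

\bibitem{Was} S. Wassermann, \emph{\cstar-algebras associated with groups with Kazhdan's property T}, Ann. of Math. 134 (1991).

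\end{thebibliography}

\end{document}
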